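\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Universality of Spin Glass Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the dynamics of mixed $p$-spin models with independent non-Gaussian couplings. For the soft spherical Langevin dynamics, the Cugliandolo--Kurchan equations remain valid if the couplings of degree $p$ have tails $o(s^{-2p/(p-1)})$. In pure models with $p\geq3$ this condition is also necessary. For Glauber dynamics with a finite sixth moment, the law of the whole trajectory is contiguous to its Gaussian counterpart. If the third moment vanishes, the two laws agree asymptotically in total variation up to time $o(N^{1/4})$.
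\end{abstract}

\section{Introduction}

The dynamics of mean-field spin glasses have served as solvable models of slow relaxation since the work of Sompolinsky and Zippelius \cite{SZ}. For the spherical $p$-spin model, Crisanti, Horner and Sommers \cite{CHS} and Cugliandolo and Kurchan \cite{CK} found that the correlation and response functions obey a closed system of integro-differential equations. This system is the starting point of the mean-field theory of aging. It is also a standard model for gradient descent on a non-convex landscape in high dimension.

The Hamiltonian is the random polynomial
\begin{equation}\label{eq:H}
H(x)=\sum_{p=2}^m\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p=1}^NJ_{i_1\ldots i_p}x_{i_1}\cdots x_{i_p},
\end{equation}
whose couplings are independent, centered and of unit variance. Continuous spins follow a Langevin diffusion, and Ising spins follow Glauber dynamics. The rigorous theory was developed for Gaussian couplings. Ben Arous and Guionnet \cite{BG} treated the Sherrington--Kirkpatrick (SK) model, which is the case $p=2$, with soft spins. Grunwald \cite{Gr} obtained large deviation bounds for its Glauber dynamics. Ben Arous, Dembo and Guionnet \cite{BDG} proved the Cugliandolo--Kurchan equations.

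At equilibrium, the role of the Gaussian assumption is well understood. The SK free energy is universal \cite{CH}. For spherical models, Sawhney and Sellke \cite{SS} proved universality of the free energy and the ground state energy under $2p$ moments. The exponent $2p$ cannot be lowered; see also \cite{Ki}.

Less is known about the dynamics. Dembo, Lubetzky and Zeitouni \cite{DLZ} proved universality for soft spins with asymmetric pair interactions, and Arnese and Hu \cite{AH} recently gave quantitative results in that setting. Dembo and Gheissari \cite{DG} allowed symmetric interactions when the drift is linear. Celentano, Cheng and Montanari \cite{CCM} treated Lipschitz flows driven by a subgaussian matrix by reducing them to approximate message passing (AMP). All of these works concern continuous variables that interact through a matrix. To our knowledge, it has remained open whether the Cugliandolo--Kurchan equations with $p\geq3$ hold for non-Gaussian couplings, even for random signs. The same is true of universality for the Glauber dynamics of the symmetric SK model.

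We answer both questions. For the Langevin dynamics, the critical tail exponent turns out to be $2p/(p-1)$. It decreases with $p$, whereas the equilibrium exponent $2p$ increases. Between the two exponents, the ground state energy per spin diverges, and yet the dynamics behaves as in the Gaussian model. For Glauber dynamics, we compare the laws of the full $N$-dimensional trajectories. For symmetric couplings the comparison extends to polynomially long times.

The method comes from the proof by Chen and Lam \cite{CL} that AMP is universal. They bound the moments of the derivatives of the orbit with respect to the disorder by isolating the dependence on one row of the matrix. These bounds then control a Gaussian interpolation. We carry out this scheme for diffusions driven by tensors and for the likelihood of a jump process. Reaching the exponent $2p/(p-1)$ requires further arguments, because the Lipschitz constant of the drift on the sphere then diverges with $N$.

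\section{Main results}

Fix $m\geq2$ and $\beta_2,\ldots,\beta_m\geq0$ with $\beta_m>0$. The letter $p$ always denotes a degree with $\beta_p>0$. For $e=(i_1,\ldots,i_p)\in[N]^p$, set $|e|=p$ and $x^e=x_{i_1}\cdots x_{i_p}$. We call $i_1,\ldots,i_p$ the sites of $e$, and write $i\in e$ if $i$ is one of them. In a formula involving $e$, it is understood that $p=|e|$. For an array $a=(a_e)$, let
$$
H_a(x)=\sum_e\beta_pa_ex^e.
$$
We use $\|\cdot\|$ for the Euclidean norm and for the induced norms of linear and multilinear maps. An event holds with high probability (w.h.p.) if its probability tends to one as $N\to\infty$.

\begin{definition}\label{def:L}
Let $\sigma\geq0$, and let $f$ be a smooth function on $[0,\infty)$ with $f'(r)/r^{m/2-1}\to\infty$ as $r\to\infty$. The Langevin dynamics associated with $a$ is the solution $x_t=x_t(a)$ of
\begin{equation}\label{eq:L}
dx_t=-f'\bigl(\|x_t\|^2/N\bigr)x_t\,dt-\nabla H_a(x_t)\,dt+\sigma\,dB_t,
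\end{equation}
where $B$ is a standard Brownian motion in $\R^N$.
\end{definition}

This is the soft spherical dynamics of \cite{BDG}, and $\sigma=0$ gives gradient flow. The solution exists for all times by Lemma \ref{lem:radius}. We assume that $x_0$ is independent of $B$, that $\|x_0\|\leq\rho_0\sqrt N$ w.h.p.\ for some constant $\rho_0$, and that
\begin{equation}\label{eq:init}
\sup_N\max_{i\in[N]}\E|x_{0,i}|^q<\infty\quad\text{for all }q\geq1.
\end{equation}
For instance, $x_0$ may be standard Gaussian, uniform on the sphere of radius $\sqrt N$, or any vector of signs.

For each $p$, let $J^{(p)}$ have mean zero and variance one. The disorder is the array $a_e=N^{-(p-1)/2}J_e$, where the $J_e$ are independent and $J_e$ is distributed as $J^{(p)}$. We denote by $g$ the corresponding array with standard normal couplings. The arrays $a$ and $g$ are independent of each other and of $(x_0,B)$.

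Let $\phi\in C^4(\R^{2k})$ have bounded partial derivatives of orders two, three and four. For $\mathbf t=(t_1,\ldots,t_k)$, define
\begin{equation}\label{eq:obs}
\Phi_N(\mathbf t;a)=\frac1N\sum_{i=1}^N\phi(x_{t_1,i},\ldots,x_{t_k,i},B_{t_1,i},\ldots,B_{t_k,i}),\qquad
\mathcal H_N(t;a)=\frac{H_a(x_t)}N.
\end{equation}

\begin{theorem}\label{thm1}
Suppose that for every $p$ with $\beta_p>0$,
\begin{equation}\label{eq:tail}
\lim_{s\to\infty}s^{\alpha_p}\,\P\bigl(|J^{(p)}|>s\bigr)=0,\qquad\text{where }\alpha_p:=\frac{2p}{p-1}.
\end{equation}
Then for every $T>0$, in probability,
$$
\sup_{\mathbf t\in[0,T]^k}\bigl|\Phi_N(\mathbf t;a)-\Phi_N(\mathbf t;g)\bigr|\to0
\quad\text{and}\quad
\sup_{t\leq T}\bigl|\mathcal H_N(t;a)-\mathcal H_N(t;g)\bigr|\to0.
$$
\end{theorem}

By mollification, the theorem also holds for every Lipschitz $\phi$.

\begin{example}\label{ex:CK}
Let $\sigma=1$, let $x_0$ be standard Gaussian, and let $f$ be a polynomial of degree larger than $m/2$ with positive leading coefficient. Put $\nu(r)=\sum_p\beta_p^2r^p$. For Gaussian couplings, \cite[Theorem 1.2]{BDG} shows that
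$$
\frac{\la x_s,x_t\ra}N\to\mathsf C(s,t),\qquad\frac{\la x_s,B_t\ra}N\to\int_0^t\mathsf R(s,u)\,du
$$
uniformly on compact sets. The limits are deterministic. The function $\mathsf C$ is symmetric, $\mathsf R(s,s)=1$, and $\mathsf R(s,t)=0$ for $t>s$. With $\mathsf K(s)=\mathsf C(s,s)$ and $\mathsf K(0)=1$, they satisfy for $s>t$
\begin{align*}
\partial_s\mathsf R(s,t)&=-f'(\mathsf K(s))\mathsf R(s,t)+\int_t^s\mathsf R(u,t)\mathsf R(s,u)\nu''(\mathsf C(s,u))\,du,\\
\partial_s\mathsf C(s,t)&=-f'(\mathsf K(s))\mathsf C(s,t)+\int_0^s\mathsf C(u,t)\mathsf R(s,u)\nu''(\mathsf C(s,u))\,du+\int_0^t\nu'(\mathsf C(s,u))\mathsf R(t,u)\,du,\\
\mathsf K'(s)&=1-2f'(\mathsf K(s))\mathsf K(s)+2\int_0^s\bigl(\nu'(\mathsf C(s,u))+\mathsf C(s,u)\nu''(\mathsf C(s,u))\bigr)\mathsf R(s,u)\,du.
\end{align*}
Both overlaps are of the form $\Phi_N$. Theorem \ref{thm1} therefore gives the same limits, in probability, for all couplings that satisfy \eqref{eq:tail}. In the pure $3$-spin model a finite third moment is enough.
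\end{example}

Condition \eqref{eq:tail} is equivalent to $\max_e|a_e|\to0$ in probability. When it fails and $p\geq3$, a single coupling can drive $p$ coordinates to order $\sqrt N$ in a bounded time.

\begin{theorem}\label{thm2}
Consider the pure model of degree $p=m\geq3$, with $x_0$ standard Gaussian. If \eqref{eq:tail} fails, then for every $T>0$ and $\rho\geq1$,
$$
\limsup_{N\to\infty}\P\Bigl(\sup_{t\leq T}\|x_t(a)\|\geq\rho\sqrt N\Bigr)>0.
$$
Consequently, in this model the conclusion of Theorem \ref{thm1} holds if and only if \eqref{eq:tail} holds. The same is true of the convergence in Example \ref{ex:CK}.
\end{theorem}

\begin{remark}
Suppose that $\P(|J^{(p)}|>s)\sim cs^{-\alpha}$ with $2p/(p-1)<\alpha<2p$. The largest $|J_e|$ has order $N^{p/\alpha}\gg\sqrt N$. It creates a localized well whose depth is much larger than $N$, and equilibrium universality fails \cite{SS,Ki}. Theorem \ref{thm1} shows that such wells have no macroscopic effect in bounded time.
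\end{remark}

We turn to Ising spins. For $x\in\{-1,1\}^N$, let $x^{(i)}$ be obtained by flipping the $i$-th coordinate.

\begin{definition}
The Glauber dynamics associated with $a$ is the Markov process on $\{-1,1\}^N$ that jumps from $x$ to $x^{(i)}$ at rate
$$
c_i^a(x)=\bigl(1+\exp\bigl(H_a(x^{(i)})-H_a(x)\bigr)\bigr)^{-1}.
$$
Its initial law is arbitrary, but does not depend on the disorder. We denote by $\mathbb Q_{N,T}^a$ the law of its trajectory on $[0,T]$, averaged over $a$.
\end{definition}

\begin{theorem}\label{thm3}
Suppose that $\E|J^{(p)}|^6<\infty$ for every $p$.
\begin{enumerate}
\item[(i)] For fixed $T$ and any measurable sets $\mathcal A_N$ of trajectories, $\mathbb Q_{N,T}^a(\mathcal A_N)\to0$ if and only if $\mathbb Q_{N,T}^g(\mathcal A_N)\to0$.
\item[(ii)] If $\beta_2=0$ or $\E(J^{(2)})^3=0$, then $d_{\mathrm{TV}}(\mathbb Q_{N,T_N}^a,\mathbb Q_{N,T_N}^g)\to0$ whenever $T_N=o(N^{1/4})$.
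\end{enumerate}
\end{theorem}

\begin{example}
By (i), any law of large numbers for the Gaussian Glauber dynamics on a bounded time interval holds for general couplings, with the same limit. By (ii), the SK models with $\pm1$ and with Gaussian couplings cannot be distinguished from one trajectory of length $o(N^{1/4})$, at any temperature. In particular, their expected two-time correlations differ by $o(1)$ uniformly on such an interval, so any aging of these correlations is common to both.
\end{example}

We now outline the proofs. For subgaussian couplings, we remove all couplings that contain a given site and show that the trajectory moves by $O(1)$ in Euclidean norm. This is a leave-one-out form of the row expansion in \cite{CL}; see \cite{BHX} for leave-one-out arguments in AMP. It gives bounded moments for the coordinates, and then for the derivatives of the trajectory in any $a_e$. For an observable $O$ as in \eqref{eq:obs} and $1\leq j\leq4$, we obtain
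$$
\|\partial_{a_e}^jO\|_{L^q}\leq\frac{C_q}{\sqrt N},\qquad\frac1{N^p}\sum_{|e|=p}\|\partial_{a_e}^jO\|_{L^{3/2}}\leq\frac CN.
$$
These estimates make the derivative of the Gaussian interpolation small.

Under \eqref{eq:tail}, two more steps are needed. After a mild truncation, we show that the Hessian is bounded on a set of delocalized configurations, and that the trajectory stays in that set. The truncated couplings cannot be restored all at once, since together they move the trajectory far enough to spoil the Hessian bound for the largest of them. We restore them by dyadic scales, from small to large. The couplings of size $r^{1-p}$ move the trajectory by about $r$, and a displacement of that size leaves their contribution to the Hessian of order $r^{1-p}r^{p-2}=1/r$. These contributions are summable.

For Theorem \ref{thm3}, the trajectory is not differentiable in the couplings, so we differentiate its likelihood instead. The derivatives are martingales, and those attached to disjoint couplings are orthogonal.

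We do not treat the hard spherical constraint, and we do not claim that \eqref{eq:tail} is necessary when $p=2$. Theorem \ref{thm3} is a comparison and does not construct the limiting dynamics. Its moment assumption and time scale have not been optimized.

Sections \ref{sec:lip}--\ref{sec:large} contain the estimates on the Hessian, the derivatives and the large couplings. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec:thm1}, \ref{sec:thm2} and \ref{sec:thm3}. The Appendix records an approximate integration by parts formula.

\section{Lipschitz property of the drift}\label{sec:lip}

Fix $T>0$ and $\rho\geq1$. Let $\theta:[0,\infty)\to[0,1]$ be smooth, equal to one on $[0,\rho^2]$ and zero on $[4\rho^2,\infty)$. Put $\theta_N(x)=\theta(\|x\|^2/N)$ and
\begin{equation}\label{eq:cut}
b_a(x)=-\theta_N(x)\bigl(f'(\|x\|^2/N)x+\nabla H_a(x)\bigr),\qquad X_t(a)=x_0+\int_0^tb_a(X_s(a))\,ds+\sigma B_t.
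\end{equation}
The processes $X(a)$ and $x(a)$ agree until their norm reaches $\rho\sqrt N$. Write
$$
\Ball=\{x:\|x\|\leq2\rho\sqrt N\},\qquad Q_r=[-r,r]^N.
$$
In Sections \ref{sec:lip}--\ref{sec:large}, suprema in time are over $[0,T]$. The constants depend on $f$ and $\sigma$ only through upper bounds for $\sigma$ and for the derivatives of $f$ on $[0,4\rho^2]$. Hence $f$ and $\sigma$ may vary with $N$ subject to such bounds. We write $Y\prec y_N$ if $\|Y\|_{L^q}\leq C_qy_N$ for every $q\geq1$, uniformly in $N$, in all indices, and over the class of arrays under consideration.

We will often use the following consequence of $\nabla H_a(0)=0$ and $\|\nabla\theta_N\|\leq CN^{-1/2}$. If $Q$ is convex, $0\in Q$, and $\|\nabla^2H_a\|\leq L$ on $Q\cap\Ball$, then on $Q$,
\begin{equation}\label{eq:lip}
\|Db_a\|\leq C(1+L),\qquad\|\theta_N\nabla H_a\|+\|\nabla(\theta_NH_a)\|\leq CL\sqrt N,\qquad|\theta_NH_a|\leq CLN.
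\end{equation}
Let $R$ be the power of two in $[N^\eta,2N^\eta)$, where $\eta=1/(100m^2)$, and set $\bar R=R^{1+1/m}$.

\begin{proposition}\label{prop:hess}
Fix $\Lambda\geq1$. Let $a$ have independent entries satisfying
$$
|a_e|\leq\Lambda R^{1-p},\qquad|\E a_e|\leq N^{1-p},\qquad\E a_e^2\leq N^{1-p},\qquad\E\bigl|N^{(p-1)/2}a_e\bigr|^{2+1/m}\leq\Lambda.
$$
Then w.h.p.\ $\|\nabla^2H_a\|\leq C_0$ on $Q_{\bar R}\cap\Ball$, where $C_0$ does not depend on $\Lambda$.
\end{proposition}

We first prove two estimates on random tensors and deduce the proposition. We then introduce the two classes of arrays used later.

\subsection{Two estimates on random tensors}

A tensor $A=(A_e)_{e\in[N]^p}$ is identified with the multilinear form $A(v^1,\ldots,v^p)$. We refer to \cite{Ve} for nets and Bernstein's inequalities. The first lemma splits vectors into flat and sparse parts, as is also done in \cite{SS}. The second adapts the argument of Kahn and Szemer\'edi \cite{FKS}.

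\begin{lemma}\label{lem:bulk}
If the entries of $A$ are independent and centered, with $\E A_e^2\leq1$ and $|A_e|\leq2N^{1/20}$, then $\|A\|\leq C\sqrt N$ w.h.p.
\end{lemma}

\begin{proof}
Take a $1/(2p)$-net of the unit sphere with at most $e^{CN}$ points. Then $\|A\|$ is at most twice the maximum of $|A(v^1,\ldots,v^p)|$ over the net. Split each vector of the net into a flat part, consisting of the coordinates of modulus at most $N^{-11/40}$, and a sparse part, which has at most $N^{11/20}$ nonzero coordinates. Expand the form by multilinearity.

A term with at least two flat arguments is a sum of independent centered variables, bounded by $2N^{-1/2}$ and of total variance at most one. By Bernstein's inequality, its modulus exceeds $u\sqrt N$ with probability at most $2e^{-cuN}$ for $u\geq1$. A large constant $u$ allows a union bound.

Every other term has at least $p-1$ sparse arguments, say the first $p-1$. It is at most the supremum of $\|A(v^1,\ldots,v^{p-1},\cdot)\|$ over unit vectors with at most $N^{11/20}$ nonzero coordinates. Up to a factor two, this supremum can be taken over $\exp(CN^{11/20}\log N)$ tuples. For a fixed tuple, the $N$ coordinates of $A(v^1,\ldots,v^{p-1},\cdot)$ are independent, with second moment at most one and subgaussian norm at most $CN^{1/20}$. By Bernstein's inequality for subexponential variables, the sum of their squares exceeds $2N$ with probability at most $2\exp(-cN^{4/5})$. Another union bound finishes the proof.
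\end{proof}

\begin{lemma}\label{lem:KS}
Suppose that the entries of $A$ are independent and centered, with $\E A_e^2\leq N^{1-p}$ and $|A_e|\leq1$. Then w.h.p., for all unit vectors $v,w$ and all $y^3,\ldots,y^p\in Q_1$,
$$
|A(v,w,y^3,\ldots,y^p)|\leq C\log^2N.
$$
\end{lemma}

\begin{proof}
If $v_1\geq\cdots\geq v_N\geq v_{N+1}=0$, then $v=\sum_n(v_n-v_{n+1})1_{[n]}$ and
$$
\sum_n(v_n-v_{n+1})\sqrt n\leq\sum_n\frac{v_n}{\sqrt n}\leq C\sqrt{\log N}\,\|v\|.
$$
It therefore suffices to prove the bound $C\sqrt{nn'}\log N$ when $y^j\in\{-1,1\}^N$ and $v,w\in\{-1,0,1\}^N$ have supports $I,I'$ of sizes $n,n'\geq1$. By symmetry, assume $n\leq n'$. Put $\tau_1=\sqrt{nn'}/N$ and $\tau_2=\sqrt{n/n'}\geq\tau_1$. Summing over $e\in I\times I'\times[N]^{p-2}$ gives
\begin{equation}\label{eq:KS}
\sum\E A_e^2\leq\frac{nn'}N,\qquad\sum\E|A_e|1_{\{|A_e|>\tau_1\}}\leq\sqrt{nn'}.
\end{equation}
We use the following Chernoff bound. A sum of independent variables in $[0,\tau]$ with total mean at most $\mu$ exceeds $2\mu+\tau u$ with probability at most $e^{-u}$.

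The contribution of the entries with $|A_e|\leq\tau_1$ has mean of modulus at most $\sqrt{nn'}$, by \eqref{eq:KS} and centering. By Bernstein's inequality, it deviates from its mean by more than $u\sqrt{nn'}$ with probability at most $2e^{-cuN}$ for $u\geq1$. A large constant $u$ handles all $3^{pN}$ choices of the vectors.

The moduli of the entries with $\tau_1<|A_e|\leq\tau_2$ sum to at most $2\sqrt{nn'}+5\tau_2n'\log N$, except with probability $N^{-5n'}$. Here $\tau_2n'=\sqrt{nn'}$, and there are at most $N^{2n'}$ pairs $(I,I')$ of the given sizes.

Finally, w.h.p.\ the sum of $A_e^2$ over all $e$ with a given first site is at most $C\log N$, simultaneously for all sites. The entries with $|A_e|>\tau_2$ then contribute at most $Cn\log N/\tau_2=C\sqrt{nn'}\log N$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hess}}

Let $A$ be the degree-$p$ part of $a$. Up to a permutation of the arguments, it suffices to bound $A(v,w,x,\ldots,x)$ for unit vectors $v,w$ and $x\in Q_{\bar R}\cap\Ball$. Write $A=\E A+A^1+A^2$, where $A_e^1$ is the centered version of $a_e1\{N^{(p-1)/2}|a_e|\leq N^{1/20}\}$.

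The mean contributes at most $N^{1-p}\|v\|_1\|w\|_1\|x\|_1^{p-2}\leq(2\rho)^{p-2}$. By Lemma \ref{lem:bulk}, $A^1$ contributes at most $CN^{1-p/2}\|x\|^{p-2}\leq C(2\rho)^{p-2}$ w.h.p. For the last part, our choice of $R$ and $\bar R$ gives
$$
\bar R^{p-2}|A_e^2|\leq2\Lambda R^{-2/m},\qquad
\E\bigl(\bar R^{p-2}A_e^2\bigr)^2\leq\Lambda R^{2m-2}N^{-1/(20m)}N^{1-p}\leq C\Lambda R^{-4/m}N^{1-p}.
$$
Lemma \ref{lem:KS}, applied with $y^j=x/\bar R$, bounds its contribution by $C\Lambda R^{-2/m}\log^2N=o(1)$. \qed

\subsection{Two classes of arrays}

All arrays below are independent of $(x_0,B)$. Constants may depend on the parameter of the class.

Let $\mathcal G(K)$ consist of the arrays with independent centered entries such that $\E\exp(\lambda N^{(p-1)/2}a_e)\leq e^{K^2\lambda^2/2}$ for all $\lambda\in\R$. For any array, set $\|a\|_*=\sum_pN^{p/2-1}\|(a_e)_{|e|=p}\|$, where the norms on the right are those of multilinear forms. Direct differentiation shows that, with $L_a=C(1+\|a\|_*)$,
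\begin{equation}\label{eq:Db}
\sup_{x\in\R^N}\|D^jb_a(x)\|\leq L_aN^{(1-j)/2},\qquad0\leq j\leq4.
\end{equation}
For $a\in\mathcal G(K)$, a union bound over a net gives $\P(\|a\|_*>u)\leq e^{CN-cu^2N}$. Hence $\|a\|_*\leq C$ w.h.p., and
\begin{equation}\label{eq:La}
e^{L_a}\prec1.
\end{equation}

Let $\mathcal T(\Lambda)$ consist of the arrays with independent entries, identically distributed within each degree, such that
\begin{equation}\label{eq:T}
|\E a_e|\leq\Lambda N^{1-p},\qquad\P(|a_e|>u)\leq\Lambda N^{-p}u^{-\alpha_p}\quad\text{for all }u>0.
\end{equation}
For such an array, define its truncation $a'$ as follows. If $|a_e|\leq R^{1-p}$, set $a_e'=a_e$. Otherwise, let $a_e'$ be an independent sample from the law of $a_e$ conditioned on $|a_e|\leq R^{1-p}$. Then $a'$ has independent entries, and it is independent of the family $(a_e1\{|a_e|>R^{1-p}\})_e$.

The tail bound in \eqref{eq:T} reads $\P(N^{(p-1)/2}|a_e|>s)\leq\Lambda s^{-\alpha_p}$, and $\alpha_p>2+1/m$. It also gives
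\begin{equation}\label{eq:trunc}
\E|a_e-a_e'|\leq CN^{-p}R^{p+1}=o(N^{1-p}),\qquad\E|a_e-a_e'|^2\leq CN^{-p}R^2=o(N^{1-p}).
\end{equation}
Thus a constant multiple of $a'$ satisfies the hypotheses of Proposition \ref{prop:hess}. For a suitable constant $L_0$, the event
\begin{equation}\label{eq:E}
\mathcal E=\bigl\{\|\nabla^2H_{a'}\|\leq L_0\text{ on }Q_{\bar R}\cap\Ball\bigr\}
\end{equation}
therefore holds w.h.p.

\section{Bounding the derivatives}\label{sec:der}

Fix $\mathbf t\in[0,T]^k$. We write the observables of the process $X$ as $O(a)=\Psi(a,X_{t_1}(a),\ldots,X_{t_k}(a))$, where $\Psi(a,z^1,\ldots,z^k)$ is either
$$
\frac1N\sum_i\phi(z_i^1,\ldots,z_i^k,B_{t_1,i},\ldots,B_{t_k,i})\qquad\text{or}\qquad\frac1N\theta_N(z^1)H_a(z^1).
$$
Since $X-\sigma B$ solves an ordinary differential equation, $X$ is smooth in $a$. Put $\partial_e=\partial/\partial a_e$.

\begin{proposition}\label{prop:der}
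For $a\in\mathcal G(K)$ and $1\leq j\leq4$,
$$
\sup_t\|\partial_e^jX_t\|\prec1,\qquad|\partial_e^jO|\prec N^{-1/2},\qquad\frac1{N^p}\sum_{|e|=p}\|\partial_e^jO\|_{L^{3/2}}\leq\frac CN.
$$
\end{proposition}

The first bound says that each derivative in $J_e$ gains a factor $N^{-(p-1)/2}$. It is the counterpart of the main estimate in \cite[Section 5]{CL}. We start by controlling single coordinates, for both classes of arrays.

\subsection{Moments of the coordinates}

\begin{lemma}\label{lem:coord}
(i) If $a\in\mathcal G(K)$, then $\sup_t|X_{t,i}(a)|\prec1$.

(ii) If $a\in\mathcal T(\Lambda)$, there are functions $W_1,\ldots,W_N$ of $(a',x_0,B)$ such that $W_i\prec1$ and, w.h.p.,
\begin{equation}\label{eq:W}
1+\sup_t|X_{t,i}(a')|\leq W_i\leq R\quad\text{for all }i.
\end{equation}
\end{lemma}

\begin{proof}
In case (i), let $\bar a=a$ and let $\pi$ be the identity. In case (ii), let $\bar a=a'$ and let $\pi$ be the projection onto $Q_R$. Let $Y$ solve \eqref{eq:cut} with drift $b_{\bar a}\circ\pi$. This drift is $L$-Lipschitz, where $L=L_a$ in case (i), and $L$ is a constant on the event $\mathcal E$ in case (ii).

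Fix $i$, and let $Y^i$ be the same process with $\bar a_e$ set to zero for all $e\ni i$. It is independent of these couplings. The drift of its $i$-th coordinate is bounded by $C|Y_{t,i}^i|$, so \eqref{eq:init} gives $\sup_t|Y_{t,i}^i|\prec1$. By Gronwall's inequality,
\begin{equation}\label{eq:cav}
\sup_t\|Y_t-Y_t^i\|\leq e^{LT}\int_0^T\|F_i(\pi(Y_t^i))\|\,dt,\qquad F_i(z):=\theta_N(z)\sum_{e\ni i}\beta_p\bar a_e\nabla z^e.
\end{equation}

Let $z\in\Ball$ be deterministic, with $z\in Q_R$ in case (ii). For $e=(i_1,\ldots,i_p)$ we have $\|\nabla z^e\|\leq\sum_l\prod_{l'\neq l}|z_{i_{l'}}|$. Hence
$$
\sum_{e\ni i,\,|e|=p}\|\nabla z^e\|^2\leq CN^{p-1}(1+z_i^2).
$$
This sum has at most $pN^{p-1}$ terms and $|\E\bar a_e|\leq CN^{1-p}$. The Cauchy--Schwarz inequality thus gives $\|\E F_i(z)\|\leq C(1+|z_i|)$. For the centered summands $\xi_e$ of $F_i(z)$ and $q\geq2$, Rosenthal's inequality in Hilbert space \cite{Pi} yields
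$$
\E\Bigl\|\sum_e\xi_e\Bigr\|^q\leq C_q\Bigl(\sum_e\E\|\xi_e\|^2\Bigr)^{q/2}+C_q\sum_e\E\|\xi_e\|^q\leq C_q'(1+|z_i|)^q.
$$
To bound the last sum, we used $\E|\bar a_e|^q\leq C_qN^{-q(p-1)/2}$ in case (i), and $\|\xi_e\|\leq CR^{1-p}R^{p-1}=C$ in case (ii).

Conditioning on $Y^i$, we conclude that the integral in \eqref{eq:cav} is $\prec1$. Together with \eqref{eq:La}, this proves (i). In case (ii), it shows that $W_i:=1+1_{\mathcal E}\sup_t|Y_{t,i}|\prec1$. Markov's inequality with $q>1/\eta$ gives $\max_iW_i\leq R$ w.h.p. On the intersection of this event with $\mathcal E$, the process $Y$ stays in $Q_R$ and so equals $X(a')$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:der}}

The drift is affine in $a_e$, with slope $h_e(x)=-\beta_p\theta_N(x)\nabla x^e$. This vector is supported on the sites of $e$. By Lemma \ref{lem:coord}, $\sup_t\|D^lh_e(X_t)\|\prec1$ for $0\leq l\leq3$. The chain rule gives
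\begin{equation}\label{eq:var}
\frac d{dt}\partial_e^jX_t=Db_a(X_t)\,\partial_e^jX_t+u_t^j+v_t^j,\qquad\partial_e^jX_0=0,
\end{equation}
where
$$
u_t^j=j\,\partial_e^{j-1}\bigl(h_e(X_t)\bigr),\qquad v_t^j=\sum_{l=2}^j\sum_{\{P_1,\ldots,P_l\}}D^lb_a(X_t)\bigl[\partial_e^{|P_1|}X_t,\ldots,\partial_e^{|P_l|}X_t\bigr].
$$
The inner sum is over the partitions of $[j]$ into $l$ blocks. Both source terms involve only derivatives of order less than $j$. Using \eqref{eq:Db}, \eqref{eq:La} and the inequalities of Gronwall and H\"older, we obtain by induction on $j$ that
$$
\sup_t\|u_t^j\|\prec1,\qquad\sup_t\|v_t^j\|\prec N^{-1/2},\qquad\sup_t\|\partial_e^jX_t\|\prec1.
$$

Let $D$ now denote differentiation in $(z^1,\ldots,z^k)$. Along the trajectory, both choices of $\Psi$ satisfy
\begin{equation}\label{eq:Psi}
|\Psi|\prec1,\qquad\|D\Psi\|\prec N^{-1/2},\qquad\|D^l\Psi\|\prec N^{-1}\quad(2\leq l\leq4).
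\end{equation}
Moreover, $\Psi$ is affine in $a_e$, with slope $0$ or $\beta_p\theta_N(z^1)(z^1)^e/N$. This slope and its derivatives are $\prec N^{-1}$. Thus $\partial_e^jO$ equals $\sum_l\la\nabla_{z^l}\Psi,\partial_e^jX_{t_l}\ra$ up to an error $\prec N^{-1}$, which proves the second bound.

For the third bound, let $U(t,s)$ be the propagator of the homogeneous part of \eqref{eq:var}, and set
$$
\lambda_s=\sum_{l=1}^k1_{\{s\leq t_l\}}U(t_l,s)^{\mathsf T}\nabla_{z^l}\Psi,\qquad\ell_i=\int_0^T|\lambda_{s,i}|\,ds.
$$
These quantities do not depend on $e$. We have $\sup_s\|\lambda_s\|\prec N^{-1/2}$, so $\sum_i\E\ell_i^2\leq C/N$ and $\sum_i\|\ell_i\|_{L^2}\leq C$. By Duhamel's formula, the main term of $\partial_e^jO$ is $\int_0^T\la\lambda_s,u_s^j+v_s^j\ra\,ds$. Since $u_s^j$ is supported on the sites of $e$,
$$
|\partial_e^jO|\leq Y_e\Bigl(\frac1N+\sum_{i\in e}\ell_i\Bigr)\quad\text{for some }Y_e\prec1.
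$$
H\"older's inequality gives $\|\partial_e^jO\|_{L^{3/2}}\leq C/N+C\sum_{i\in e}\|\ell_i\|_{L^2}$. Averaging over $e$ finishes the proof. \qed

\section{Restoring the large couplings}\label{sec:large}

This section compares the trajectory of an array in $\mathcal T(\Lambda)$ with that of its truncation. Put $\gamma=1/(2m)$ and $\delta=\gamma/(2m)$.

\begin{proposition}\label{prop:large}
Let $a\in\mathcal T(\Lambda)$. There are constants $C$ and $L$ such that the following holds for every fixed power of two $r_0\geq C$, outside an event of probability at most $Cr_0^{-\delta}+o(1)$. If $|a_e|\leq r_0^{1-p}$ for all $e$, then:
\begin{enumerate}
\item[(a)] $\sum_i\sup_t|X_{t,i}(a)-X_{t,i}(a')|^2\leq R^3$;
\item[(b)] there is a convex set $Q$ with $Q_{r_0}\subseteq Q\subseteq Q_{\bar R}$ such that $X_t(a)\in Q$ for all $t\leq T$ and $\|\nabla^2H_a\|\leq L$ on $Q\cap\Ball$.
\end{enumerate}
\end{proposition}

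\subsection{Dyadic decomposition}

A scale is a power of two $r$ with $r_0\leq r\leq R/2$. For each scale, let
$$
E_r=\bigl\{e:(2r)^{1-p}<|a_e|\leq r^{1-p}\bigr\},
$$
and let $V_r$ be the set of sites of its elements. Since $(p-1)\alpha_p=2p$,
\begin{equation}\label{eq:Er}
\P(e\in E_r)\leq Cr^{2p}N^{-p}.
\end{equation}
Let $a^r$ equal $a$ on $\bigcup_{r'\geq r}E_{r'}$ and $a'$ elsewhere, and let $a^R=a'$. Write $X^r=X(a^r)$ and
$$
Z_r=\Bigl\{i:\sup_t|X_{t,i}^{2r}-X_{t,i}^R|>1\Bigr\}.
$$

\begin{lemma}\label{lem:good}
Outside an event of probability $Cr_0^{-\delta}+o(1)$, both $\mathcal E$ and \eqref{eq:W} hold, and:
\begin{enumerate}
\item[(1)] distinct elements of $\bigcup_rE_r$ have no common site;
\item[(2)] for every scale $r$ and every $p$, $|E_r\cap[N]^p|\leq r^{2p+\delta}$ and $W_i\leq r^\delta$ for all $i\in V_r$;
\item[(3)] for every scale $r$, if $|Z_r|\leq R^3$, then $Z_r\cap V_r=\emptyset$.
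\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Er}, the expected number of pairs violating (1) is at most $CR^{4m}/N=o(1)$. The sets $E_r$ are independent of $(W_i)$. Hence (2) fails at scale $r$ with probability at most $Cr^{-\delta}+C_qr^{2m-q\delta}$. We take $q$ large and sum over the scales.

The set $Z_r$ is determined by $a'$, $x_0$, $B$ and the variables $a_e1\{e\in E_{r'}\}$ with $r'\geq2r$. Given these, the probability that $e\in E_r$ is at most twice the bound \eqref{eq:Er}. If $|Z_r|\leq R^3$, at most $pR^3N^{p-1}$ indices of degree $p$ have a site in $Z_r$. So (3) fails with probability at most $CR^{2m+3}N^{-1}\log N=o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}

We work on the event of Lemma \ref{lem:good}. Let $\Delta_r=H_{a^r}-H_{a^{2r}}$. This polynomial involves only the indices $e\in E_r$, with coefficients bounded by $Cr^{1-p}$. Define the box
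$$
Q^r=\bigl\{z\in Q_{\bar R}:|z_i|\leq3(r')^{1+\gamma}\text{ for all scales }r'\geq r\text{ and all }i\in V_{r'}\bigr\}.
$$
By (1), $\nabla^2\Delta_{r'}$ is block diagonal with blocks of size at most $m$. For $r'\geq r$, its norm on $Q^r$ is at most
$$
C\max_p\,(r')^{1-p+(1+\gamma)(p-2)}\leq C(r')^{-1/2}.
$$
Summing over $r'$ and using $\mathcal E$, we find a constant $L$, independent of $r$ and $r_0$, such that
\begin{equation}\label{eq:Qr}
\|\nabla^2H_{a^r}\|\leq L\quad\text{on }Q^r\cap\Ball.
\end{equation}

Set $d_r(t)=\int_0^t\|b_{a^r}(X_s^r)-b_{a^{2r}}(X_s^{2r})\|\,ds$. Minkowski's inequality gives
\begin{equation}\label{eq:mink}
\Bigl(\sum_i\sup_{s\leq t}|X_{s,i}^r-X_{s,i}^{2r}|^2\Bigr)^{1/2}\leq d_r(t).
\end{equation}
We prove by downward induction on the scale that
\begin{equation}\label{eq:ind}
\sup_t|X_{t,i}^{2r}|\leq r^\delta\quad\text{for all }i\in V_r,\qquad d_r(T)\leq r^{1+\gamma}.
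\end{equation}
Suppose that this holds at all scales larger than $r$. The sum of $(r')^{1+\gamma}$ over all scales is at most $R^{1+\gamma}$, so \eqref{eq:mink} gives $|Z_r|\leq R^3$. The first claim in \eqref{eq:ind} now follows from (3), \eqref{eq:W} and (2). Together with (1) and (2), it implies
\begin{equation}\label{eq:force}
\sup_t\|\nabla\Delta_r(X_t^{2r})\|\leq C\sum_pr^{p+\delta/2}\,r^{1-p}\,r^{(p-1)\delta}\leq Cr^{1+\gamma/2}.
\end{equation}

Next, let $\|z-X_t^{2r}\|\leq r^{1+\gamma}$. For each scale $r'\geq r$, the induction hypothesis gives $\|z-X_t^{2r'}\|\leq2(r')^{1+\gamma}$. Hence $|z_i|\leq3(r')^{1+\gamma}$ on $V_{r'}$. Also $\|z\|_\infty\leq R+R^{1+\gamma}\leq\bar R$ for large $N$. Thus $z\in Q^r$. In particular, $X_t^r$ and $X_t^{2r}$ both lie in $Q^r$ as long as $d_r(t)\leq r^{1+\gamma}$. During that time, \eqref{eq:lip}, \eqref{eq:Qr} and \eqref{eq:force} give
$$
d_r'(t)\leq Cd_r(t)+Cr^{1+\gamma/2},
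$$
and so $d_r(t)\leq C'r^{1+\gamma/2}$. This is less than $r^{1+\gamma}$ if $r_0$ is large. By continuity the bound persists up to time $T$, which closes the induction.

If $|a_e|\leq r_0^{1-p}$ for all $e$, then $a^{r_0}=a$. Assertion (a) follows by summing \eqref{eq:mink} over the scales, and (b) holds with $Q=Q^{r_0}$. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

We first treat bounded couplings for the process with the radial cutoff. We then remove the boundedness assumption, and finally the cutoff.

\begin{proposition}\label{prop:bdd}
Suppose that each $J^{(p)}$ is bounded. For either observable of Section \ref{sec:der}, $\sup_{\mathbf t}|O(a)-O(g)|\to0$ in probability.
\end{proposition}

\subsection{Gaussian interpolation}

\begin{proof}[Proof of Proposition \ref{prop:bdd}]
Fix $\mathbf t$. Let $\bar O=\E[O(g)\mid x_0,B]$ and $F(a)=(O(a)-\bar O)^2$.

Consider a direction $\dot a_e=N^{-(p-1)/2}\dot J_e$ with $\sum_e\dot J_e^2=1$. On $\Ball$ we have $\|\nabla H_{\dot a}\|\leq C$ and $|H_{\dot a}|\leq C\sqrt N$. The derivative of $X_t$ in any such direction therefore has norm at most $Ce^{L_aT}$. By \eqref{eq:Psi}, the gradient of $O$ in the variables $(J_e)$ has norm $\prec N^{-1/2}$. The Gaussian Poincar\'e inequality gives $\E F(g)\leq C/N$.

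For $0\leq\tau\leq1$, let $a(\tau)=\sqrt\tau\,a+\sqrt{1-\tau}\,g$. Then
$$
\frac d{d\tau}\E F(a(\tau))=\frac12\sum_e\E\Bigl[\Bigl(\frac{a_e}{\sqrt\tau}-\frac{g_e}{\sqrt{1-\tau}}\Bigr)\partial_eF(a(\tau))\Bigr].
$$
We apply Gaussian integration by parts to $g_e$ and Lemma \ref{lem:ibp} to $a_e$. The terms containing $\partial_e^2F$ cancel, because the variances agree. Let $a^{e,u}(\tau)$ denote $a(\tau)$ with $a_e$ replaced by $ua_e$. We obtain
$$
\Bigl|\frac d{d\tau}\E F(a(\tau))\Bigr|\leq C\sum_e\Bigl(N^{-3(p-1)/2}\,\E|\partial_e^3F(a(\tau))|+N^{-2(p-1)}\int_0^1\E|\partial_e^4F(a^{e,u}(\tau))|\,du\Bigr).
$$
All arrays in this formula belong to one class $\mathcal G(K)$. Since $\partial_e^3F=2(O-\bar O)\partial_e^3O+6\,\partial_eO\,\partial_e^2O$, Proposition \ref{prop:der} gives $\sum_{|e|=p}\E|\partial_e^3F|\leq CN^{p-1}$. It also gives $\E|\partial_e^4F|\leq CN^{-1/2}$. The right-hand side is thus at most
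$$
C\sum_p\bigl(N^{-(p-1)/2}+N^{3/2-p}\bigr)\leq CN^{-1/2}.
$$
It follows that $\E F(a)\leq CN^{-1/2}$, and so $O(a)-O(g)\to0$ in $L^2$.

To make this uniform in $\mathbf t$, note from \eqref{eq:Db} that
$$
\|X_t-X_s\|\leq L_a\sqrt N|t-s|+\sigma\|B_t-B_s\|.
$$
Moreover, $N^{-1}\E\sup_{|t-s|\leq h}\|B_t-B_s\|^2\to0$ as $h\to0$, uniformly in $N$. Both observables are Lipschitz functions of $(X_{t_l},B_{t_l})_{l\leq k}/\sqrt N$ on bounded sets, with tight Lipschitz constants. The claim follows by taking a finite grid of times and letting its mesh tend to zero.
\end{proof}

\subsection{An a priori bound on the radius}

\begin{lemma}\label{lem:radius}
For every array, the solution of \eqref{eq:L} exists for all times. For every $T$, there is $\rho_1$ such that $\sup_{t\leq T}\|x_t(g)\|\leq\rho_1\sqrt N$ w.h.p.
\end{lemma}

\begin{proof}
By It\^o's formula, $\mathsf K_t=\|x_t\|^2/N$ has drift at most
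$$
\sigma^2-2f'(\mathsf K_t)\mathsf K_t+C\|a\|_*\bigl(1+\mathsf K_t^{m/2}\bigr).
$$
By the assumption on $f$, this is bounded above by a constant depending only on an upper bound for $\|a\|_*$. This excludes explosion. The martingale part, stopped when $\mathsf K$ reaches a fixed level, has variance $O(1/N)$. The second assertion follows from Doob's inequality, since $\|g\|_*\leq C$ and $\mathsf K_0\leq\rho_0^2$ w.h.p.
\end{proof}

\subsection{Main argument}

Take $\rho=\rho_1+1$. Under \eqref{eq:tail}, the array $a$ belongs to $\mathcal T(\Lambda)$ for some $\Lambda$. Furthermore, for each fixed $r_0$, w.h.p.\ $|a_e|\leq r_0^{1-p}$ for all $e$. Letting $r_0\to\infty$ in Proposition \ref{prop:large}, we see that w.h.p.\ $X(a)$ stays in $Q_{\bar R}$ and
\begin{equation}\label{eq:s1}
\sup_t\|X_t(a)-X_t(a')\|\leq R^{3/2}=o(\sqrt N).
\end{equation}
By \eqref{eq:T} and Markov's inequality, w.h.p.\ $a$ and $a'$ differ in at most $R^{2m+1}$ entries, each time by at most two. Thus
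\begin{equation}\label{eq:s2}
\sup_{Q_{\bar R}}|H_a-H_{a'}|\leq CR^{3m+2}=o(N).
\end{equation}

Fix $\eps\in(0,1)$. Choose a bounded function $\tilde J^{(p)}$ of $J^{(p)}$ with mean zero, variance one and $\E(J^{(p)}-\tilde J^{(p)})^2\leq\eps^2$. Let $\tilde a$ be the resulting array. By \eqref{eq:trunc}, the array $(a'-\tilde a)/(2\eps)$ satisfies the hypotheses of Proposition \ref{prop:hess} for large $N$, with a value of $\Lambda$ depending on $\eps$. Hence, by \eqref{eq:lip}, w.h.p.
\begin{equation}\label{eq:s3}
\|b_{a'}-b_{\tilde a}\|\leq C\eps\sqrt N\quad\text{and}\quad|\theta_N(H_{a'}-H_{\tilde a})|\leq C\eps N\quad\text{on }Q_{\bar R}.
\end{equation}
Here and below, $C$ does not depend on $\eps$. By Lemma \ref{lem:coord}, both $X(a')$ and $X(\tilde a)$ stay in $Q_R$ w.h.p. On $\mathcal E$, the drift $b_{a'}$ is $C$-Lipschitz there. Gronwall's inequality gives, w.h.p.,
\begin{equation}\label{eq:s4}
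\sup_t\|X_t(a')-X_t(\tilde a)\|\leq C\eps\sqrt N.
\end{equation}

The variables $\sup_t\|X_t(a')\|/\sqrt N$ and $\sup_t\|B_t\|/\sqrt N$ are tight. On $\mathcal E$, the function $\theta_NH_{a'}/N$ is $CN^{-1/2}$-Lipschitz on $Q_{\bar R}$. Therefore \eqref{eq:s1}--\eqref{eq:s4} imply, for both observables,
$$
\sup_{\mathbf t}|O(a)-O(\tilde a)|\leq\eps\,\Gamma_N\quad\text{w.h.p.},
$$
where $(\Gamma_N)$ is tight and does not depend on $\eps$. Apply Proposition \ref{prop:bdd} to $\tilde a$ and let $\eps\to0$. This shows that $\sup_{\mathbf t}|O(a)-O(g)|\to0$ in probability.

By Lemma \ref{lem:radius}, $X(g)=x(g)$ on $[0,T]$ w.h.p. Taking $O=\|X_t\|^2/N$, we find that $\sup_t\|X_t(a)\|<\rho\sqrt N$ w.h.p. The cutoff is then inactive for $a$ as well, and the theorem follows. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

We choose a subsequence and a unit of time for which the largest coupling has order one. We then treat that coupling as a perturbation of an array covered by Proposition \ref{prop:large}. Write $\alpha=\alpha_p$ and $\beta=\beta_p$.

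\subsection{Isolating one coupling}

Let $\psi(s)=s^\alpha\P(|J^{(p)}|>s)$, so that $\limsup_{s\to\infty}\psi(s)>0$. There is a sequence $s_n\to\infty$ with
$$
\psi(s_n)\geq c>0,\qquad\sup_{s\leq s_n}\psi(s)\leq C\psi(s_n).
$$
This is clear if $\psi$ is bounded. Otherwise, choose $s_n\leq n$ with $\psi(s_n)\geq\frac12\sup_{s\leq n}\psi(s)$. We work along $N=\lceil\P(|J^{(p)}|>s_n)^{-1/p}\rceil$. The number $\omega=s_nN^{-(p-1)/2}$ satisfies $\omega^\alpha\sim\psi(s_n)$, so $\omega\geq\omega_0$ for a constant $\omega_0>0$.

The process $x_{t/\omega}$ solves \eqref{eq:L} with $f/\omega$, $\sigma/\sqrt\omega$ and the array $J_e/s_n$. In the rest of this section, $x$ and $a$ denote the rescaled process and array. Sections \ref{sec:lip}--\ref{sec:large} apply to the rescaled equation, with horizon $T'=\omega_0T$. It suffices to show that $\|x\|$ reaches $\rho\sqrt N$ by time $T'$ with probability bounded away from zero. By construction,
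\begin{equation}\label{eq:resc}
\begin{gathered}
\E a_e=0,\qquad\E a_e^2\leq CN^{1-p},\qquad N^p\,\P(|a_e|>1)\to1,\\
N^p\,\P(|a_e|>u)\leq Cu^{-\alpha}\quad\text{for }0<u\leq1.
\end{gathered}
\end{equation}

Let $r_0$ be a large power of two, to be chosen below, and let $u_0=r_0^{1-p}$. Let $\hat a$ have independent entries distributed as $a_e$ conditioned on $|a_e|\leq u_0$. For large $N$,
$$
|\E\hat a_e|\leq2\P(|a_e|>u_0)+2\E a_e^2\leq CN^{1-p}.
$$
Hence $\hat a\in\mathcal T(\Lambda)$ for large $N$, with $\Lambda$ independent of $r_0$.

Let $\mathcal A$ be the event that exactly one index $e$ has $|a_e|>u_0$, and that this index has $p$ distinct sites and $|a_e|>1$. By \eqref{eq:resc}, $\P(\mathcal A)\geq c(r_0)>0$. Conditionally on $\mathcal A$, we may generate $a$ from $\hat a$ as follows. Choose an independent uniform index $e$ with distinct sites. Replace $\hat a_e$ by an independent copy of $a_e$ conditioned on $|a_e|>1$. Then
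$$
H_a(x)=H_{\hat a}(x)+Ax^e,\qquad|A|\geq\beta/2.
$$
Similarly, we generate $x_0$ from an independent standard Gaussian vector $\hat x_0$ by resampling the coordinates at the sites of $e$.

Let $\hat X$ be the process \eqref{eq:cut} for $\hat a$, started at $\hat x_0$ and driven by the same Brownian motion as $x$. It is independent of $e$. Apply Proposition \ref{prop:large} and Lemma \ref{lem:coord}(ii) to $\hat a$. On the resulting event, all but $R^3$ sites satisfy $\sup_t|\hat X_{t,i}|\leq W_i$. If $r_0$ and $M$ are large constants, then with probability at least $1/2$, assertion (b) of that proposition holds and
\begin{equation}\label{eq:M}
\sup_{t\leq T'}|\hat X_{t,i}|\leq M\quad\text{for all }i\in e.
\end{equation}
For any $y\in\R^N$, the points $\hat X_t$ and $\hat X_t+y$ lie in $(1+\|y\|/r_0)Q$. Since $\nabla^2H_{\hat a}$ is homogeneous of degree $p-2$, assertion (b) and \eqref{eq:lip} give
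\begin{equation}\label{eq:rest}
\|b_{\hat a}(\hat X_t+y)-b_{\hat a}(\hat X_t)\|\leq C\|y\|\bigl(1+\|y\|/r_0\bigr)^{p-2},
\end{equation}
with $C$ independent of $r_0$.

Choose signs $(\epsilon_i)_{i\in e}$ with $A\prod_i\epsilon_i<0$. For a large constant $M'$, we also require that $\epsilon_ix_{0,i}\in[M',M'+1]$ for all $i\in e$. Given everything except the resampled coordinates, this has a fixed positive probability. It remains to show that on the intersection of these events, $\|x\|$ reaches $\rho\sqrt N$ by time $T'$.

\subsection{Blow-up}

Suppose that it does not. Then $y=x-\hat X$ solves
$$
\dot y=-A\nabla x^e+b_{\hat a}(\hat X+y)-b_{\hat a}(\hat X)\quad\text{on }[0,T'].
$$
Let $v_i=\epsilon_i$ for $i\in e$ and $v_i=0$ otherwise. Write $y=\lambda v+z$ with $z\perp v$, and let $\bar z$ be the restriction of $z$ to the sites of $e$. For $\kappa\in(0,1)$, consider the region
$$
\mathcal C=\{\lambda\geq M'/2,\ \|z\|\leq\kappa\lambda\}.
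$$
For $i\in e$, the $i$-th coordinate of $-A\nabla y^e$ equals $|A|\epsilon_i\prod_{j\in e,\,j\neq i}(\lambda+\epsilon_jz_j)$. Also $\sum_{j\in e,\,j\neq i}\epsilon_jz_j=-\epsilon_iz_i$. We expand the product and use \eqref{eq:M} and \eqref{eq:rest}. For $M'\geq2M\geq2$, this gives on $\mathcal C$
$$
\dot y=|A|\lambda^{p-1}\Bigl(v-\frac{\bar z}\lambda+w\Bigr),\qquad\|w\|\leq C\Bigl(\kappa^2+\frac1{r_0}+\frac M{M'}\Bigr).
$$
The assumption $p\geq3$ is used here, to bound \eqref{eq:rest} by $C\lambda^{p-1}(1/\lambda+1/r_0)$.

Choose $\kappa$ small, then $r_0$ and $M$ large, and then $M'$ large. We can ensure that $\|w\|\leq\kappa/4$ on $\mathcal C$ and that $y_0$ lies in the interior of $\mathcal C$. Since $\bar z\perp v$ and $\la z,\bar z\ra\geq0$, on $\mathcal C$ we have
$$
\dot\lambda\geq\tfrac12|A|\lambda^{p-1},\qquad\frac d{dt}\|z\|\leq\tfrac\kappa4|A|\lambda^{p-1}<\kappa\dot\lambda\quad\text{whenever }z\neq0.
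$$
Thus $y$ cannot leave $\mathcal C$, and $\dot\lambda\geq\beta\lambda^{p-1}/4$ throughout. This forces $\lambda$ to blow up by time $C(M')^{2-p}$, which is less than $T'$ for large $M'$. As $y$ is continuous on $[0,T']$, we have a contradiction.

The last assertions of the theorem follow from Theorem \ref{thm1} and Lemma \ref{lem:radius}, by considering the observable $\|x_t\|^2/N$. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec:thm3}

Girsanov's formula was combined with a Lindeberg argument for asymmetric diffusions in \cite{DLZ}. Here we change one coupling at a time and use the martingale structure of the resulting likelihood ratios. The interpolation is by mixtures of the two laws, as in \cite{KY}. We may assume that $1\leq T\leq N^{1/4}$. Put $\eps=N^{-1/6}$, so that $\eps^2T\leq1$.

\subsection{Derivatives of the likelihood}

Fix an array $a$ with $|a_e|\leq\eps$ for all $e$, and let $P_a$ be the law of its Glauber dynamics. Let $n_i(t)$ count the flips of spin $i$, and put $\tilde n_i(t)=n_i(t)-\int_0^tc_i^a(x_s)\,ds$. The martingales $\tilde n_i$ have no common jumps. Since the rates are at most one, the $n_i(T)$ are dominated by independent Poisson variables of mean $T$.

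For $|u|\leq\eps$, let $a^{e\to u}$ be obtained by replacing $a_e$ with $u$, and let $r_i^u=c_i^{a^{e\to u}}/c_i^a$. This ratio equals one unless $i\in e$. Moreover $|\log r_i^u|\leq C\eps$, and the derivatives of $\log r_i^u$ in $u$ are bounded. The density of $P_{a^{e\to u}}$ with respect to $P_a$ up to time $t$ is
\begin{equation}\label{eq:Z}
Z_t^{e,u}=\exp\sum_{i\in e}\Bigl(\int_0^t\log r_i^u(x_{s-})\,dn_i(s)-\int_0^t(r_i^u-1)c_i^a(x_s)\,ds\Bigr).
\end{equation}
The sum is over the distinct sites of $e$. The density satisfies
\begin{equation}\label{eq:dZ}
dZ_t^{e,u}=Z_{t-}^{e,u}\sum_{i\in e}\bigl(r_i^u(x_{t-})-1\bigr)\,d\tilde n_i(t).
\end{equation}

\begin{lemma}\label{lem:Z}
For $0\leq j\leq4$ and $|u|\leq\eps$, we have $\|\partial_u^jZ_T^{e,u}\|_{L^2(P_a)}\leq CT^{j/2}$. If $T$ is fixed, then also $\sup_{t\leq T}|\partial_u^jZ_t^{e,u}|\leq C_T\sum_{i\in e}w_i$, where $w_i=\exp(Cn_i(T))$ and $C\geq1$.
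\end{lemma}

\begin{proof}
The second bound follows by differentiating \eqref{eq:Z}. For the first, drop the superscripts and fix $q\geq2$. The variable $Z_T^q$ is the product of the mean-one density \eqref{eq:Z}, with $r_i^q$ in place of $r_i$, and the factor
$$
\exp\sum_{i\in e}\int_0^T\bigl(r_i^q-1-q(r_i-1)\bigr)c_i\,ds\leq\exp(C_q\eps^2T).
$$
So $\|Z_T\|_{L^q}\leq C_q$. Next,
$$
\partial_u\log Z_T=\sum_{i\in e}\Bigl(\int_0^T\partial_u\log r_i\,d\tilde n_i+\int_0^T(\partial_u\log r_i)(1-r_i)c_i\,ds\Bigr).
$$
By Burkholder's inequality, its $L^q$ norm is at most $C_q(\sqrt T+\eps T)\leq2C_q\sqrt T$. For $j\geq2$, \eqref{eq:Z} gives directly $\|\partial_u^j\log Z_T\|_{L^q}\leq C_qT\leq C_qT^{j/2}$. The chain rule and H\"older's inequality finish the proof.
\end{proof}

\subsection{Main argument}

Let $\mu_p^1$ and $\mu_p^0$ be the laws of the random entries $a_e$ and $g_e$, conditioned on $[-\eps,\eps]$. The sixth moment assumption gives $N^p\,\P(|a_e|>\eps)\to0$, and the same holds for $g$. This conditioning therefore changes the two path laws by $o(1)$ in total variation, uniformly in $T$. The assumption also gives
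$$
\E|a_e|^j1_{\{|a_e|>\eps\}}\leq CN^{-3(p-1)}\eps^{j-6}\leq CN^{-p}\quad\text{for }0\leq j\leq3.
$$
Hence the signed measure $\zeta_p=\mu_p^1-\mu_p^0$ has total mass zero and satisfies
\begin{equation}\label{eq:mom}
\begin{gathered}
\Bigl|\int u\,d\zeta_p\Bigr|+\Bigl|\int u^2\,d\zeta_p\Bigr|+\int u^4\,d|\zeta_p|\leq CN^{-p},\\
\int u^3\,d\zeta_p=N^{-3(p-1)/2}\,\E(J^{(p)})^3+O(N^{-p}).
\end{gathered}
\end{equation}

For $0\leq\tau\leq1$, now let $a$ have independent entries with laws $(1-\tau)\mu_p^0+\tau\mu_p^1$. Write $\E_\tau$ for the expectation over this array and its dynamics. For a set $\mathcal A$ of trajectories, put $\varphi(\tau)=\E_\tau1_{\mathcal A}$. Differentiating the product measure gives
\begin{equation}\label{eq:phi}
\varphi'(\tau)=\sum_e\E_\tau\int P_{a^{e\to u}}(\mathcal A)\,\zeta_p(du)=\E_\tau[1_{\mathcal A}S_T],
\end{equation}
where
$$
S_t=\sum_eM_t^e,\qquad M_t^e=\int Z_t^{e,u}\,\zeta_p(du).
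$$
By \eqref{eq:dZ}, $M^e$ starts at zero and is a sum of stochastic integrals against $\tilde n_i$ for $i\in e$. Consequently, $M_T^e$ and $M_T^{e'}$ are orthogonal under $P_a$ if $e$ and $e'$ have no common site.

We first prove (ii). Under its hypothesis, the third moment in \eqref{eq:mom} is $O(N^{-p})$ for every $p$, because $3(p-1)/2\geq p$ when $p\geq3$. Expand $Z_T^{e,u}$ at $u=0$ to third order, with integral remainder. Lemma \ref{lem:Z} and \eqref{eq:mom} give $\|M_T^e\|_{L^2(P_a)}\leq CT^2N^{-p}$. By orthogonality,
$$
\|S_T\|_{L^2(P_a)}^2\leq\sum_{i=1}^N\Bigl(\sum_{e\ni i}\|M_T^e\|_{L^2(P_a)}\Bigr)^2\leq\frac{CT^4}N.
$$
From \eqref{eq:phi}, $|\varphi(1)-\varphi(0)|\leq CT^2/\sqrt N$ uniformly in $\mathcal A$. This proves (ii).

For (i), fix $T$. The third moment in \eqref{eq:mom} is always $O(N^{1/2-p})$. The same expansion and the second bound of Lemma \ref{lem:Z} give $\sup_t|M_t^e|\leq CN^{1/2-p}\sum_{i\in e}w_i$. A flip of spin $i$ therefore changes $S$ by at most $CN^{-1/2}(w_i+N^{-1}\sum_jw_j)$. Since $n_i(T)\leq w_i$, the quadratic variation satisfies
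$$
[S]_T\leq\frac CN\sum_{i=1}^Nw_i^3.
$$
The right-hand side is dominated by an average of i.i.d.\ variables with all moments finite, whose law does not depend on $a$ or $N$. Such an average converges to its mean in every $L^q$. Burkholder's inequality \cite{Bu} states that $\|S_T\|_{L^q}\leq(q-1)\|[S]_T^{1/2}\|_{L^q}$ for $q\geq2$. So there is a constant $C_1$, independent of $q$ and $\tau$, such that $\|S_T\|_{L^q}\leq C_1q$ for all $N\geq N(q)$.

H\"older's inequality in \eqref{eq:phi} now gives $|\varphi'|\leq C_1q\,\varphi^{1-1/q}$, and hence
$$
\bigl|\varphi(\tau)^{1/q}-\varphi(\tau')^{1/q}\bigr|\leq C_1|\tau-\tau'|.
$$
Take $\mathcal A=\mathcal A_N$. If $\varphi(\tau)\to0$ and $|\tau-\tau'|\leq1/(2C_1)$, then $\limsup_N\varphi(\tau')\leq2^{-q}$ for every $q$, so $\varphi(\tau')\to0$. Finitely many such steps connect $\tau=0$ with $\tau=1$ in either direction. This proves (i). \qed

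\appendix
\section{Approximate integration by parts}

The following is a standard case of the cumulant expansion; see \cite{KKP}.

\begin{lemma}\label{lem:ibp}
Let $\xi$ be centered with $|\xi|\leq h$, and let $\psi\in C^3(\R)$. Then
$$
\Bigl|\E[\xi\psi(\xi)]-\E\xi^2\,\E\psi'(\xi)-\tfrac12\E\xi^3\,\E\psi''(\xi)\Bigr|\leq2h^4\int_0^1\E|\psi'''(u\xi)|\,du.
$$
\end{lemma}

\begin{proof}
Denote the integral on the right by $I$. Taylor's formula at zero and $\E\xi=0$ give
\begin{gather*}
\bigl|\E[\xi\psi(\xi)]-\psi'(0)\E\xi^2-\tfrac12\psi''(0)\E\xi^3\bigr|\leq\tfrac12h^4I,\\
|\E\psi'(\xi)-\psi'(0)|\leq h^2I,\qquad|\E\psi''(\xi)-\psi''(0)|\leq hI.
\end{gather*}
Combining these three inequalities proves the lemma.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AH} M. Arnese and K. Hu. Quantitative propagation of chaos and universality for asymmetric Langevin spin glass dynamics. arXiv:2604.05234, 2026.

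\bibitem{BHX} Z. Bao, Q. Han, and X. Xu. A leave-one-out approach to approximate message passing. \emph{Ann. Appl. Probab.}, 2025.

\bibitem{BDG} G. Ben Arous, A. Dembo, and A. Guionnet. Cugliandolo--Kurchan equations for dynamics of spin-glasses. \emph{Probab. Theory Related Fields}, 136:619--660, 2006.

\bibitem{BG} G. Ben Arous and A. Guionnet. Symmetric Langevin spin glass dynamics. \emph{Ann. Probab.}, 25:1367--1422, 1997.

\bibitem{Bu} D. L. Burkholder. Sharp inequalities for martingales and stochastic integrals. \emph{Ast\'erisque}, 157--158:75--94, 1988.

\bibitem{CH} P. Carmona and Y. Hu. Universality in Sherrington--Kirkpatrick's spin glass model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 42:215--222, 2006.

\bibitem{CCM} M. Celentano, C. Cheng, and A. Montanari. The high-dimensional asymptotics of first order methods with random data. arXiv:2112.07572, 2021.

\bibitem{CL} W.-K. Chen and W.-K. Lam. Universality of approximate message passing algorithms. \emph{Electron. J. Probab.}, 26, 2021. arXiv:2003.10431.

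\bibitem{CHS} A. Crisanti, H. Horner, and H.-J. Sommers. The spherical $p$-spin interaction spin-glass model: the dynamics. \emph{Z. Phys. B}, 92:257--271, 1993.

\bibitem{CK} L. F. Cugliandolo and J. Kurchan. Analytical solution of the off-equilibrium dynamics of a long-range spin-glass model. \emph{Phys. Rev. Lett.}, 71:173--176, 1993.

\bibitem{DG} A. Dembo and R. Gheissari. Diffusions interacting through a random matrix: universality via stochastic Taylor expansion. \emph{Probab. Theory Related Fields}, 180:1057--1097, 2021.

\bibitem{DLZ} A. Dembo, E. Lubetzky, and O. Zeitouni. Universality for Langevin-like spin glass dynamics. \emph{Ann. Appl. Probab.}, 31:2864--2880, 2021.

\bibitem{FKS} J. Friedman, J. Kahn, and E. Szemer\'edi. On the second eigenvalue of random regular graphs. In \emph{Proc. 21st ACM Symposium on Theory of Computing}, 587--598, 1989.

\bibitem{Gr} M. Grunwald. Sanov results for Glauber spin-glass dynamics. \emph{Probab. Theory Related Fields}, 106:187--232, 1996.

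\bibitem{KKP} A. M. Khorunzhy, B. A. Khoruzhenko, and L. A. Pastur. Asymptotic properties of large random matrices with independent entries. \emph{J. Math. Phys.}, 37:5033--5060, 1996.

\bibitem{Ki} T. Kim. A sharp universality dichotomy for the free energy of spherical spin glasses. arXiv:2601.08599, 2026.

\bibitem{KY} A. Knowles and J. Yin. Anisotropic local laws for random matrices. \emph{Probab. Theory Related Fields}, 169:257--352, 2017.

\bibitem{Pi} I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.}, 22:1679--1706, 1994.

\bibitem{SS} M. Sawhney and M. Sellke. Free energy universality of spherical spin glasses. arXiv:2408.13701, 2024.

\bibitem{SZ} H. Sompolinsky and A. Zippelius. Relaxational dynamics of the Edwards--Anderson model and the mean-field theory of spin-glasses. \emph{Phys. Rev. B}, 25:6860--6875, 1982.

\bibitem{Ve} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

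\end{thebibliography}}

\end{document}
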